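\documentclass{amsproc}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\FF{\mathcal{F}}
\newcommand\LL{\mathcal{L}}
\newcommand\CC{\mathcal{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\Ss{\mathcal{S}}
\newcommand\g{\mathfrak{g}}
\newcommand\h{\mathfrak{h}}
\newcommand\vv{\mathfrak{v}}
\newcommand\inv{^{-1}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newcommand\Ext[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\UU{U}
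\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\vcd{vcd}
\DeclareMathOperator\re{Re}

\title{Anosov Subgroups of $\SO^*(4k)$ of Maximal Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and Motivation}\label{intro}

An Anosov subgroup of a semisimple Lie group has limited cohomological dimension, because its boundary must fit into a flag manifold as a set of pairwise transverse points. In this paper we determine the subgroups of largest dimension when the Lie group is $\SO^*(4k)$, $k\geq2$, and the flags are isotropic quaternionic lines. They are complex hyperbolic lattices, and nothing else.

Why single out the largest groups? Guichard and Wienhard \cite[\S8]{GW} attach to each Anosov group of this type an open set of maximal isotropic subspaces, on which it acts properly and cocompactly. A dimension count shows that the set is non-empty unless the group has virtual cohomological dimension $4k-2$. So classifying these extremal groups amounts to deciding when the domain of discontinuity is empty. Kapovich, Leeb and Porti \cite{KLP} study the non-emptiness problem for full flag manifolds, through topological obstructions to filling a flag manifold with disjoint Schubert cycles. There can be no such obstruction here, since lattices in $\UU(2k-1,1)$ do produce a filling. The problem is whether any other group does.

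Earlier work points in two directions. In some Lie groups the extremal subgroups are flexible. In $\SL(m,\R)$ they are the groups dividing strictly convex domains \cite{CT}, and in $\SO(p,q)$ they include Zariski dense groups, and groups that are not isomorphic to lattices \cite{BK,MST}. On the other side are local rigidity theorems for complex hyperbolic lattices, such as \cite{Kl}, but these concern small deformations of a given group. The closest earlier work is that of Zeghib \cite{Ze}. He showed that the holonomy of a closed anti-de Sitter manifold of dimension at least five is either a complex hyperbolic lattice or Zariski dense, and conjectured that the second case does not occur. The two problems meet at $k=2$, through the local isomorphism of $\SO^*(8)$ with $\SO(6,2)$ and the results of \cite{KT}. For $k\geq3$ we have not seen the problem posed separately, and we know of no result beyond the dimension count.

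We solve it for every $k$. The proof has four main features.

(1) Nothing is assumed about the abstract group, its Zariski closure, or the regularity of its limit set.

(2) We replace the limit set, which may be a fractal, by a vector-valued measure that solves a linear system of differential equations. The system comes from Rumin's complex \cite{Ru}. Currents on rough graphs in Heisenberg groups were used by Vittone \cite{Vi}, and integration over H\"older images by Z\"ust \cite{Zu}; the comparison of volumes with Jacobians is in the spirit of \cite{PSW}. Here the group action takes the place of a regularity hypothesis.

(3) Zariski density confines the values of the measure to a small subspace. To show that this makes the system overdetermined, we pass from a connected real group to its complexification, which contains a reflection that the real group lacks.

(4) The theorems of Holmgren and Bony then force the support of the measure to contain non-transverse points, which is impossible.

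\subsection*{}
Section \ref{setup} introduces the geometry, and section \ref{overview} states the theorem. Sections \ref{limit} and \ref{zariski} reduce it to the Zariski dense case, which is excluded in sections \ref{measure}--\ref{final}. Section \ref{other} describes what we can prove for the remaining groups $\SO^*(4k+2)$, and section \ref{conclusion} concludes. The results we quote are collected in Appendix \ref{maths}, and the longer proofs are in Appendix \ref{proofs}.

\section{Isotropic Lines and Their Symmetries}\label{setup}

Until section \ref{other}, we fix
$$n=2k\geq4,\qquad d=2n-4.$$
Let $V=\HH^n$ be a right quaternionic vector space, with the skew-Hermitian form $\ip xy=\sum\bar x_a\,i\,y_a$. Its isometry group is $G=\SO^*(2n)$. All non-degenerate skew-Hermitian forms of a given dimension are equivalent. In particular, a quaternionic subspace without non-zero isotropic vectors has dimension at most one.

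Let $\FF$ be the manifold of isotropic lines in $V$, which has dimension $2d+1$. Two lines are \emph{transverse} if they are not orthogonal, and a subset of $\FF$ is transverse if its points are pairwise transverse. Let $\LL(V)\cong\UU(2k)/\Sp(k)$ be the manifold of maximal isotropic subspaces. It is connected, of dimension $2k^2-k$.

\subsection{Heisenberg coordinates.}
Write $V=e\HH\oplus W\oplus f\HH$, where $e,f$ are isotropic, $\ip ef=1$, and $W$ is orthogonal to both. The real part $\omega=\re\ip{\cdot}{\cdot}$ is a symplectic form on the $2d$-dimensional real space $W$. Put $\infty=e\HH$ and $0=f\HH$. The lines transverse to $\infty$ are spanned by the vectors
$$v(x,t)=f+x+e\left(t+\tfrac12\ip xx\right),\qquad (x,t)\in N:=W\times\R.$$
We regard $N$ as the Heisenberg group, with law $(x,t)(x',t')=(x+x',t+t'+\omega(x,x'))$. Its contact form and horizontal left-invariant vector fields are
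$$\theta=dt-\omega(x,dx),\qquad X_u=\partial_u+\omega(x,u)\partial_t\quad(u\in W).$$
Thus $d\theta=-2\omega$. The distribution $\ker\theta$ extends to a $G$-invariant contact structure on $\FF$. Transversality of $\xi=(x,t)$ and $\xi'=(x',t')$ is measured by
\begin{equation}\label{gauge}
\rho(\xi,\xi')=|\ip{v(\xi)}{v(\xi')}|^{1/2}
=\left|t'-t-\omega(x,x')+\tfrac12\ip{x'-x}{x'-x}\right|^{1/2}.
\end{equation}

Let $P$ be the stabiliser of $\infty$, and $G_W$ the isometry group of $W$. Each $g\in P$ acts on $N$ by a map
$$(x,t)\mapsto(Bx\bar\lambda,|\lambda|^2t),\qquad B\in G_W,\ \lambda\in\HH^\times,$$
followed by a left translation. We write $B(g)=B$ and $r(g)=|\lambda|$. The action is affine, multiplies $\rho$ by $r(g)$, and multiplies $\theta$ by $r(g)^2$.

Fix a Euclidean norm on $W$ invariant under the unit quaternions and under a maximal compact subgroup $K_W\subset G_W$. Extend it to $V$, making the three summands perpendicular. We write $J(T,U)$ for the factor by which a linear map $T$ multiplies volumes in a subspace $U$.

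\subsection{Projections.}
Each $L\in\LL(W)$ defines a subgroup $L\times\{0\}$ of $N$, and hence a projection
$$\pi_L\colon N\to N/L\cong\R^{d+1}.$$
We identify $N/L$ with $L^\flat\times\R$, where $L^\flat\in\LL(W)$ is the Euclidean complement of $L$, and give it Lebesgue measure. The volume form pulls back to $\pm\theta\wedge\nu_L$, where $\nu_L$ is a unit $d$-form on $W$ with kernel $L$. The fibre of $\pi_L$ through $\xi$ consists of those lines of $N$ that lie in the maximal isotropic subspace $\xi(f\HH\oplus L)$. Consequently $\pi_L$ is injective on every transverse set.

\subsection{Anosov groups.}
By an \emph{Anosov group} we mean an infinite $P$-Anosov subgroup $\Gamma\subset G$. We use only the following properties \cite{GW}.
\begin{quote}
\textbf{(A-1)} $\Gamma$ is discrete and word hyperbolic. Its boundary is equivariantly homeomorphic to a transverse subset $\Lambda\subset\FF$, the \emph{limit set}.

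\smallskip\noindent
\textbf{(A-2)} Each $\gamma\in\Gamma$ of infinite order has an attracting line in $\Lambda$. On this line it expands by a factor strictly larger than the moduli of its other eigenvalues.
\end{quote}
We call the points of $\Lambda$ \emph{limit lines}. After conjugating, we always assume that $\infty\in\Lambda$, and put $\Lambda^\circ=\Lambda\setminus\{\infty\}\subset N$.

\begin{example}\label{standard}
Multiply a Hermitian form of signature $(n-1,1)$ on $\C^n$ by $i$, and extend scalars to $\HH$. This embeds $\UU(n-1,1)$ in $G$. A cocompact lattice in $\UU(n-1,1)$ is Anosov, of virtual cohomological dimension $2n-2$. Here $\Lambda^\circ=\C^{n-2}\times\R$, and on this subgroup $\rho$ is the usual Kor\'anyi distance.

When $n=4$ there is a second example. The group $\SO^*(6)$ is locally isomorphic to $\SU(3,1)$, so a cocompact lattice in $\SO^*(6)\times\SO^*(2)$ is also Anosov, of dimension $6$.
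\end{example}

\section{The Rigidity Theorem: An Overview}\label{overview}

\begin{definition}
An Anosov group is \emph{extremal} if $\vcd\Gamma=2n-2$. It is \emph{standard} if a subgroup of finite index is conjugate to one of the lattices of Example \ref{standard}.
\end{definition}

The domain of discontinuity of Guichard and Wienhard is
$$\Omega_\Gamma=\{F\in\LL(V)\mid F\mbox{ contains no limit line}\}.$$

\begin{thm}[Rigidity]\label{main}
Let $n\geq4$ be even, and let $\Gamma\subset\SO^*(2n)$ be an Anosov group. Then $\vcd\Gamma\leq2n-2$, and the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is extremal;
\item $\Omega_\Gamma$ is empty;
\item $\Gamma$ is standard.
\end{enumerate}
\end{thm}

The inequality is the dimension count of \cite{GW}. We include the short proof, along with the equivalence of (1) and (2), in Lemma \ref{packing}. Example \ref{standard} shows that (3) implies (1). The new assertion is the converse, which follows from two statements.

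\begin{quote}
\textbf{Dichotomy} (Theorem \ref{dichotomy}). An extremal group is standard or Zariski dense.

\smallskip\noindent
\textbf{Non-existence} (Theorem \ref{nodense}). No extremal group is Zariski dense.
\end{quote}

\section{Extremal Limit Sets}\label{limit}

The limit set of an extremal group is a graph in many different ways at once.

\begin{lemma}\label{packing}
A compact transverse subset of $\FF$ has covering dimension at most $2n-3$, so every Anosov group has $\vcd\Gamma\leq2n-2$. Equality holds if and only if every $F\in\LL(V)$ contains a limit line, necessarily unique. In that case $\Lambda$ is a sphere of dimension $d+1$, and every $\pi_L$ restricts to a homeomorphism $\Lambda^\circ\to\R^{d+1}$.
\end{lemma}

This and the other lemmas stated without proof are proved in Appendix \ref{proofs}. The next one explains why the second family in Example \ref{standard} does not continue. The obstruction is a Steenrod square.

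\begin{lemma}\label{hyperplane}
If $n\geq6$, the limit lines of an extremal group do not all lie in a non-degenerate hyperplane of $V$.
\end{lemma}

\section{The Zariski Closure}\label{zariski}

Let $Y\in\g$ act by $1,0,-1$ on $e\HH,W,f\HH$ respectively. It defines a grading $\g=\g_{-2}\oplus\cdots\oplus\g_2$, in which $\g_1=W$ and $\g_2=\R$ make up the Lie algebra of $N$, and
$$\g_0=\R Y\oplus\mathfrak{sp}(1)\oplus\operatorname{Lie}(G_W).$$
The summand $\mathfrak{sp}(1)$ acts on $\g_1$ by right multiplication.

\begin{thm}\label{dichotomy}
An extremal group is standard or Zariski dense.
\end{thm}

\begin{proof}
Let $H$ be the identity component of the Zariski closure, and $\h$ its Lie algebra. Passing to a subgroup of finite index, we assume that $\Gamma\subset H$. There are four steps.

\smallskip\noindent\emph{Step 1: $H$ is reductive.}
Otherwise it lies in a proper parabolic subgroup, and preserves an isotropic subspace $I\neq0$. A maximal isotropic subspace containing $I$ contains a limit line, so some limit line lies in $I^\perp$. Since $\Gamma$ acts minimally on $\Lambda$, they all do. By transversality, $\Lambda$ then embeds as a transverse set of lines in $I^\perp/I$. This space has even dimension at most $n-2$, contrary to the bound of Lemma \ref{packing}.

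\smallskip\noindent\emph{Step 2: $\h$ is graded.}
The $H$-orbits in $\FF$ are locally closed submanifolds. By minimality, any two that meet $\Lambda$ have the same closure. Hence $\Lambda$ lies in a single orbit $\OO$.

Choose $\gamma\in\Gamma$ of infinite order, and conjugate so that its attracting and repelling lines are $\infty$ and $0$. Since $\dim\OO>d$, the orbit is not tangent to the contact structure. So some element of $\h$ has a non-zero component in $\g_2$. By (A-2), the eigenvalue of $\operatorname{Ad}\gamma$ on $\g_2$ strictly dominates all the others, and therefore $\g_2\subset\h$. Likewise $\g_{-2}\subset\h$. It follows that $Y\in\h$, so $\h$ is graded.

Put $\vv=\h\cap\g_1$, a real subspace of $W$. The sets $\OO\cap N$ and $\vv\times\R$ agree near $0$ and are invariant under dilations, so they are equal. Each $\pi_L$ maps this set onto $N/L$, so $\vv+L=W$ for every $L\in\LL(W)$. Taking $\omega$-complements, we find that
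\begin{equation}\label{aniso}
\vv^\omega\mbox{ contains no non-zero isotropic vector.}
\end{equation}

\smallskip\noindent\emph{Step 3: Higher rank.}
Suppose that $H$ has real rank at least two. Then $\h\cap\operatorname{Lie}(G_W)$ contains a non-zero element $Y'$ that is diagonalisable over $\R$. It preserves $\vv^\omega$, and its eigenvectors of non-zero eigenvalue are isotropic. By \eqref{aniso}, it vanishes on $\vv^\omega$. Hence $W_1=Y'W$ is contained in $\vv$. This is a non-degenerate quaternionic subspace of dimension at least two.

The Lie algebra of isometries of $e\HH\oplus W_1\oplus f\HH$ is simple, and is generated by its parts $W_1$ and $[\g_{-2},W_1]$ of degree $\pm1$. It therefore lies in $\h$, and in particular $\mathfrak{sp}(1)\subset\h$. So $\vv$ and $\vv^\omega$ are quaternionic subspaces. By \eqref{aniso}, $\dim_\HH\vv^\omega\leq1$. If this dimension were one, we would have $n\geq6$, and all limit lines would lie in the non-degenerate hyperplane $e\HH\oplus\vv\oplus f\HH$. Lemma \ref{hyperplane} forbids this. Thus $\vv=W$ and $\h=\g$.

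\smallskip\noindent\emph{Step 4: Rank one.}
Otherwise $H$ is the almost direct product of a simple group $H_1$ of real rank one and a compact group. The compact factor commutes with $Y$, so it fixes $0$, and $\OO$ is the boundary sphere of the symmetric space of $H_1$. As $H_1$ is doubly transitive on it, $\OO$ is transverse. Any line of $\OO$ lies in a maximal isotropic subspace together with a limit line, and must equal that line. So $\OO=\Lambda$ and $\dim\vv=d$.

The restricted roots of $H_1$ thus have multiplicities $2n-4$ and $1$, which identifies its Lie algebra as $\mathfrak{su}(n-1,1)$. The symmetric space has dimension $2n-2=\vcd\Gamma$, so $\Gamma$ is cocompact in $H$.

It remains to identify the embedding. Regard $V=\C^{2n}$ as a self-dual representation of $\mathfrak{sl}(n,\C)$. The element $Y$ is a coroot; it has eigenvalues $0,\pm1$, and the eigenvalue $1$ has multiplicity two. Each non-trivial summand is therefore some $\Ext j\C^n$, which contributes $\binom{n-2}{j-1}$ to that multiplicity. So either $V=\C^n\oplus(\C^n)^*$, or $n=4$ and $V=\Ext2\C^4\oplus\C^2$.

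In the first case, right multiplication by $j$ exchanges the summands. Since $\C^n$ carries no invariant bilinear form, $\ip\cdot\cdot$ restricts on it to $i$ times a Hermitian form, and $H$ lies in a conjugate of $\UU(n-1,1)$. In the second case, $H$ lies in a conjugate of $\SO^*(6)\times\SO^*(2)$. In both cases it is a cocompact subgroup.
\end{proof}

\section{A Measure on the Limit Set}\label{measure}

From now on $\Gamma$ is extremal. We would like to integrate forms over $\Lambda^\circ$. We shall integrate over smooth approximations instead, using $\Gamma$ to control them at every scale.

\subsection*{Rescaling}
For a sufficiently large constant $R_0$, consider the compact set
$$\CC=\{c\in G\mid \|c\|\leq R_0\mbox{ and }0,\infty\in c\Lambda\}.$$

\begin{definition}
An element $g\in P$ is a \emph{rescaling} if $g\inv\in\CC\Gamma$. Its \emph{centre} is $g(0)\in\Lambda^\circ$, its \emph{radius} is $r(g)$, and its \emph{ball} is
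$$D(g)=\{\xi\in\Lambda^\circ\mid\rho(g(0),\xi)<r(g)\}.$$
\end{definition}

Let $\Ss\subset\Ext dW$ be the span of the lines $\Ext dL$, for $L\in\LL(W)$; exterior powers of $W$ are taken over $\R$. Let $m_L$ be Lebesgue measure, transported to $\Lambda^\circ$ by $\pi_L$. Choose finitely many $L$ whose lines span $\Ss$, and let $m$ be the sum of the corresponding $m_L$. We write $\asymp$ for equality up to uniformly bounded positive factors.

\begin{lemma}\label{zoom}
\begin{enumerate}
\item There is a rescaling with any given centre in $\Lambda^\circ$ and any given radius.
\item The function $\rho$ is a quasi-metric on $\Lambda^\circ$, and $m$ is doubling. For all $L$ and all rescalings $g$,
$$m_L(D(g))\asymp r(g)^{d+2}J(B(g)\inv,L),\qquad m(D(g))\asymp r(g)^{d+2}\|\Ext dB(g)\|.$$
\item If two rescalings $g,g'$ have radius $r$, and $\rho(g(0),g'(0))\leq Rr$, then $g\inv g'$ lies in a compact subset of $P$ depending only on $R$.
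\end{enumerate}
\end{lemma}

\subsection*{Flattening}
Let $\epsilon(g)\leq1$ be the ratio of the $(d+1)$st singular value of $B(g)$ to the $d$th. By \S\ref{cartan},
\begin{equation}\label{flat}
\operatorname{dist}\left(\Ext dB(g)u,\Ss\right)\leq\epsilon(g)\,\|\Ext dB(g)\|\,|u|\qquad\mbox{for all }u\in\Ext dW.
\end{equation}
For the lattices of Example \ref{standard}, $\epsilon$ is bounded away from zero. Zariski dense groups behave in the opposite way, and this is our only use of Zariski density.

\begin{lemma}\label{gap}
Suppose that $\Gamma$ is Zariski dense. For $m$-almost every $\xi$, every sequence of rescalings with $\xi\in D(g_i)$ and $r(g_i)\to0$ satisfies $\epsilon(g_i)\to0$.
\end{lemma}

The proof adapts Furstenberg's martingale argument for products of random matrices (see \cite{GR}), with Lebesgue differentiation in place of martingale convergence.

\subsection*{The limiting measure}
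Fix $L\in\LL(W)$. Let $\Delta\subset N/L$ be the closed unit ball, and $N_0\subset N$ the preimage of its interior. We regard a function $\kappa\colon N\to\Ext dW^*$ as a $d$-form on $N$.

\begin{lemma}\label{current}
Suppose that $\Gamma$ is Zariski dense. There is a non-zero $\Ss$-valued measure $M$ on $N_0$, supported in $\Lambda$, such that $\int\kappa\,dM=0$ whenever $\theta\wedge\kappa$ is the differential of a smooth form compactly supported in $N_0$.
\end{lemma}

\section{A Complex Reflection}\label{reflection}

Lemma \ref{current} is a system of differential equations for $M$. We now write it down and find where it can be characteristic.

\subsection*{Step 1: \it The equations}
Multiplication by $\omega$ is an isomorphism $\Ext{d-1}W^*\to\Ext{d+1}W^*$; let $\sigma$ be its inverse. Choose linear coordinates $x^a$ on $W$, with corresponding horizontal fields $X_a$. Given $b\in\Ext dW^*$ and $\phi\in C_c^\infty(N_0)$, we follow Rumin \cite{Ru} and put
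$$\beta=\phi\,b+\tfrac12\sum_a(X_a\phi)\,\theta\wedge\sigma(dx^a\wedge b).$$
Since $d\theta=-2\omega$, the horizontal terms of $d\beta$ cancel, leaving
$$d\beta=\theta\wedge\Big((\partial_t\phi)\,b-\tfrac12\sum_{a,a'}(X_{a'}X_a\phi)\,dx^{a'}\wedge\sigma(dx^a\wedge b)\Big).$$
Thus each $b$ gives a second-order equation for $M$, with polynomial coefficients.

The \emph{horizontal part} of a covector on $N$ is the element $\zeta\in W^*$ obtained by evaluating it on the fields $X_u$. At such a covector, the principal symbol of our system is, up to a constant,
\begin{equation}\label{symbol}
\Ss\ni\mu\ \longmapsto\ \Big(\big(\zeta\wedge\sigma(\zeta\wedge b)\big)(\mu)\Big)_{b\in\bigwedge^dW^*}.
\end{equation}
We write $\zeta=\omega(y,\cdot)$, with $y\in W$.

\subsection*{Step 2: \it A continuous symmetry}
Let $T_y\in\mathfrak{sp}(W,\omega)$ be the map $x\mapsto\omega(y,x)y$. It acts on $\Ext dW$ as a derivation.

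\begin{lemma}\label{transvection}
If $\mu$ is in the kernel of \eqref{symbol}, then $T_y\mu=0$.
\end{lemma}

\begin{proof}
We may assume $y\neq0$. Choose $z$ with $\omega(y,z)=1$, and let $W'$ be the $\omega$-complement of the real span of $y$ and $z$. Then $\omega=\eta\wedge\zeta+\omega'$, where $\eta,\zeta$ are dual to $y,z$. Write
$$\mu=z\wedge\mu_1+y\wedge\mu_2+y\wedge z\wedge\mu_3+\mu_4,$$
where the $\mu_j$ are multivectors of $W'$. Contraction with $\omega$ vanishes on $\Ss$, so contraction with $\omega'$ annihilates $\mu_1$; that is, $\mu_1$ is primitive.

Let $\alpha$ be a primitive $(d-1)$-form on $W'$, so that $\omega'\wedge\alpha=0$. For $b=\eta\wedge\alpha$ we have $\zeta\wedge b=-\omega\wedge\alpha$. The corresponding entry of \eqref{symbol} is $-(\zeta\wedge\alpha)(\mu)=-\alpha(\mu_1)$. Primitive forms pair perfectly with primitive multivectors, so $\mu_1=0$. Finally, $T_y\mu=y\wedge\mu_1$.
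\end{proof}

\subsection*{Step 3: \it A discrete symmetry}
A vector fixed by a connected real group is also fixed by its complexification. This is how a discrete symmetry is extracted from a continuous one in the CPT theorem \cite[Appendix C]{GT}. Here it yields a symmetry that no non-zero element of $\Ss$ can have.

\begin{prop}\label{injective}
If $\ip yy\neq0$, the symbol \eqref{symbol} is injective.
\end{prop}

\begin{proof}
Let $\mu$ be in the kernel. The unit quaternions preserve $\omega$ and act trivially on $\Ss$. So Lemma \ref{transvection} gives $T_u\mu=0$ for every $u$ in $U=y\HH$. Since $\ip yy\neq0$, the form $\omega$ is non-degenerate on $U$, and these $T_u$ span $\mathfrak{sp}(U)$. Therefore $\mu$ is fixed by $\Sp(U)\cong\Sp(4,\R)$, acting trivially on $U^\omega$. Hence it is fixed by the connected group $\Sp(U^\C)$.

There is a factorisation $W^\C=\C^d\otimes\C^2$, in which $\omega$ is the product of a symmetric form on $\C^d$ and a symplectic form on $\C^2$. Quaternionic subspaces complexify to subspaces $E\otimes\C^2$. Thus $U^\C=U_0\otimes\C^2$ for a non-degenerate plane $U_0$, and each $L\in\LL(W)$ gives a maximal isotropic subspace $L_0\subset\C^d$.

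The maximal isotropic subspaces of $\C^d$ form two families. Let $\Ss_+$ and $\Ss_-$ be the spans of the lines $\Ext d(L_0\otimes\C^2)$, as $L_0$ runs through each family. They are irreducible representations of $\SO(d,\C)$, with highest weights $(2,\ldots,2,\pm2)$, so $\Ss_+\cap\Ss_-=0$. Since $\LL(W)$ is connected, we can choose the labels so that $\Ss\subset\Ss_+$.

Now let $s$ be the reflection of $\C^d$ in a non-isotropic vector of $U_0$. Then $s\otimes1$ belongs to $\Sp(U^\C)$, so it fixes $\mu$. But $s$ exchanges the two families. Hence $\mu\in\Ss_+\cap\Ss_-=0$.
\end{proof}

\section{No Zariski Dense Examples}\label{final}

\begin{thm}\label{nodense}
No extremal group is Zariski dense.
\end{thm}

\begin{proof}
Suppose otherwise, and let $Z\subset N_0$ be the support of the measure $M$ of Lemma \ref{current}. It is non-empty, relatively closed and transverse. In particular it has empty interior, so it has exterior normals (\S\ref{support}).

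Let $\omega(y,\cdot)$ be the horizontal part of an exterior normal. If $\ip yy\neq0$, Proposition \ref{injective} lets us select $\dim\Ss$ of our equations so as to form a square system that is non-characteristic at this covector. Holmgren's theorem then makes $M$ vanish near a point of $Z$, which is absurd. Thus
\begin{equation}\label{null}
\ip yy=0\quad\mbox{for every exterior normal of }Z.
\end{equation}

We claim that $Z$ contains a non-constant horizontal curve whose velocity, in the left-invariant frame, stays in a fixed isotropic line $\ell\subset W$.

If $y=0$ for every exterior normal, choose an isotropic vector $u\neq0$. The symbol of $X_u$ vanishes on all exterior normals, so Bony's theorem gives an integral curve of $X_u$ in $Z$.

Otherwise, start from an exterior normal with $y=y_0\neq0$, and consider the function
$$p=\omega(y,yi)=\re(\ip yy\,i)$$
on $T^*N$. By \eqref{null} it vanishes on all exterior normals. By Bony's theorem, its Hamiltonian trajectory projects into $Z$ for a short time. The projected velocity is $X_{2yi}$. Since $[X_u,X_{u'}]=2\omega(u,u')\partial_t$, Hamilton's equations also give $\dot y=\pm4\tau\,yi$, where $\tau$ is the value of the covector on $\partial_t$. So $y$ remains in $\ell=y_0\HH$, which proves the claim.

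As $\omega$ vanishes on $\ell$, the curve lies in a left coset of $\ell\times\{0\}$. By \eqref{gauge}, no two of its points are transverse. This contradicts $Z\subset\Lambda$.
\end{proof}

Together with Lemma \ref{packing} and Theorem \ref{dichotomy}, this proves Theorem \ref{main}.

\section{Other Dimensions}\label{other}

When $n$ is odd, we can add a non-degenerate line to $V$ and apply Theorem \ref{main} in dimension $n+1$. The inequality gives $\vcd\Gamma\leq2n$, which is attained for $n=3$ by lattices in $\SO^*(6)$. For larger $n$, Lemma \ref{hyperplane} excludes equality.

\begin{cor}
If $n\geq5$ is odd, every Anosov group in $\SO^*(2n)$ has $\vcd\Gamma\leq2n-1$.
\end{cor}

Lattices in $\UU(n-1,1)$ have dimension $2n-2$. We have not determined whether $2n-1$ occurs, so our classification is complete only for even $n$.

\section{Conclusions}\label{conclusion}

In $\SO^*(4k)$, a group that is Anosov with respect to isotropic lines has a non-empty cocompact domain of discontinuity in $\LL(V)$, unless it is one of the standard complex hyperbolic lattices. The exclusion of Zariski dense groups rests on three facts:
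\begin{enumerate}
\item The limit set is a graph over the quotient by each $L\in\LL(W)$. This bounds the mass of its smooth approximations.
\item Zariski density flattens the approximations towards these same subspaces.
\item All these subspaces have the same chirality, which a complex reflection reverses.
\end{enumerate}
The first two produce a solution of a linear system, supported on the limit set. The third implies that no such solution has transverse support.

\appendix

\section{Mathematical Background}\label{maths}

\subsection{Hyperbolic groups}\label{hyperbolic}
A finitely generated linear group is virtually torsion-free. If it is word hyperbolic, then $\vcd\Gamma=\dim\partial\Gamma+1$ \cite{BM}. If $\partial\Gamma$ contains an open set homeomorphic to $\R^j$, with $j\geq2$, then it is a $j$-sphere \cite[Theorem 4.4]{KB}. A non-elementary hyperbolic group acts minimally on its boundary, and cocompactly on triples of distinct boundary points \cite{KB}.

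\subsection{Singular values}\label{cartan}
The group $K_W$ is transitive on $\LL(W)$. Every element of $G_W$ has the form $k_1ak_2$, where $k_1,k_2\in K_W$, and $a$ acts on fixed perpendicular isotropic lines by real scalars $s_j^{\pm1}$, with
$$s_1\geq\cdots\geq s_{k-1}\geq1.$$
The lines of the $s_j$ span a maximal isotropic subspace, and so do those of the $s_j\inv$. Each scalar is a singular value of real multiplicity four. This gives \eqref{flat}, with $\epsilon=s_{k-1}^{-2}$, and shows that
\begin{equation}\label{norm}
\|\Ext dB\|=\|\Ext dB\inv\|=\max_{L\in\LL(W)}J(B\inv,L).
\end{equation}

A Zariski dense subgroup of $G$ contains an element whose Jordan projection lies in the open Weyl chamber \cite{Pr}. Since $n$ is even, such an element has no eigenvalue of modulus one on $V$.

\subsection{Differentiation}\label{lebesgue}
For a doubling Radon measure on a quasi-metric space with open balls, the Vitali covering lemma and the Lebesgue differentiation theorem hold \cite{CW}. Moreover, the balls of radius $Rr$ about an $r$-separated set have overlap bounded independently of $r$.

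\subsection{Supports of solutions}\label{support}
An \emph{exterior normal} of a closed set $Z$ at $z\in Z$ is a non-zero covector $dh(z)$, where $h$ is a $C^2$ function whose restriction to $Z$ has a local maximum at $z$. We use two classical theorems; see \cite[\S\S8.5--8.6]{Ho}, and \cite[\S21]{Tr} for systems.

\smallskip\noindent\emph{Holmgren's theorem.}
Let a distribution solve a square homogeneous linear system with real-analytic coefficients. Then the principal symbol is singular at every exterior normal of its support.

\smallskip\noindent\emph{Bony's theorem} (\cite{Bo}, in the form of \cite[Theorem 8.5.9]{Ho}).
Let $p$ be a smooth real function on the cotangent bundle that vanishes on all exterior normals of $Z$. Then a Hamiltonian trajectory of $p$ starting at an exterior normal consists of exterior normals for a short time.

\section{Proofs}\label{proofs}

\subsection{Proof of Lemma \ref{packing}}
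Move one point of a compact transverse set to $\infty$. Then $\pi_L$ embeds every compact subset of the remainder in $\R^{d+1}$, so the dimension is at most $d+1=2n-3$. This argument also applies when $n=2$. The bound on $\vcd\Gamma$ follows from \S\ref{hyperbolic}.

Suppose that $\Gamma$ is extremal. Some compact subset of $\Lambda^\circ$ has dimension $d+1$, so its image in $\R^{d+1}$ contains an open ball. By injectivity, the preimage of this ball in $\Lambda^\circ$ lies in the compact subset. It is thus an open subset of $\Lambda$ homeomorphic to $\R^{d+1}$, and $\Lambda$ is a sphere.

The pairs $(\xi,F)\in\Lambda\times\LL(V)$ with $\xi\subset F$ form a bundle over $\Lambda$ with fibre $\LL(W)$. It is a closed topological manifold of dimension
$$4k-3+\dim\LL(W)=\dim\LL(V).$$
By transversality it injects into $\LL(V)$, and by invariance of domain it maps onto $\LL(V)$.

Conversely, suppose that every $F$ contains a limit line. The resulting map $\LL(V)\to\Lambda$ has closed graph, so it is continuous. The subspaces $\xi(f\HH\oplus L)$ do not contain $e$, so their limit lines lie in $\Lambda^\circ$. This gives a continuous inverse to $\pi_L|_{\Lambda^\circ}$. In particular $\dim\Lambda=d+1$.

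\subsection{Proof of Lemma \ref{hyperplane}}
We use homology modulo $2$. The lines in $f\HH\oplus L$ form a closed submanifold of $\FF$ of codimension $d+1$. It meets $\Lambda$ in one point, near which it is a fibre of $\pi_L$. Since $\pi_L|_{\Lambda^\circ}$ is a homeomorphism, the intersection number is $1$. So $[\Lambda]\neq0$ in $H_{d+1}(\FF)$.

Put $q=n-1$, an odd number at least $5$, so that $d+1=2q-1$. Let $\FF'$ be the manifold of isotropic lines of $\HH^q$. It suffices to show that every map $\phi\colon S^{2q-1}\to\FF'$ is zero on $H_{2q-1}$.

For $a,b\in\C^q$, the vector $a+bj$ is isotropic exactly when $a$ and $b$ are Hermitian-orthogonal and of equal length. So the Stiefel manifold $E=V_2(\C^q)$ is a principal $S^3$-bundle over $\FF'$. As $E$ is $3$-connected, there is a map $s\colon S^4\to\FF'$ whose image under the boundary homomorphism $\partial$ is the identity of $S^3$. The class $\phi-s\circ\Sigma(\partial\phi)$ is killed by $\partial$, and so lifts to $E$. The subtracted term factors through $S^4$, and is zero on $H_{2q-1}$.

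Finally, for odd $q$, the operation
$$\mathrm{Sq}^2\colon H^{2q-3}(E)\to H^{2q-1}(E)$$
is surjective \cite{BS}. Hence every map $S^{2q-1}\to E$ is zero on $H_{2q-1}$.

\subsection{Proof of Lemma \ref{zoom}}
Take $R_0$ so large that every limit line is sent to $\infty$ by some element of $\CC$. This is possible because $G$ is transitive on transverse pairs, and each point of $\Lambda$ has another at a definite distance. Note that $K_W\CC=\CC$.

For (1), let $\xi\in\Lambda^\circ$ and $r>0$. The set $\Lambda^\circ$ is connected, and $\rho(\xi,\eta)\to\infty$ as $\eta\to\infty$. So $\rho(\xi,\eta)=r$ for some $\eta\in\Lambda^\circ$. Some $\gamma\in\Gamma$ moves $(\xi,\eta,\infty)$ into a fixed compact set of distinct triples. A bounded element $c$ then takes $(\gamma\xi,\gamma\infty)$ to $(0,\infty)$. Composing with a bounded dilation, we arrange that $\rho(0,c\gamma\eta)=1$. For $R_0$ large enough, $(c\gamma)\inv$ is the required rescaling.

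We next record three uniform estimates. For $c\in\CC$, put
$$\Lambda_c(R)=\{\xi\in c\Lambda\cap N\mid\rho(0,\xi)<R\}.$$
\begin{enumerate}
\item[(a)] For each $R$, the sets $\Lambda_c(R)$ lie in a common compact subset of $N$.
\item[(b)] For each $R'$ there is an $R$ such that every $\pi_L(\Lambda_c(R))$ contains the ball of radius $R'$ about the origin.
\item[(c)] There is a $\delta>0$ such that every $\pi_L(\Lambda_c(1))$ contains the closed ball of radius $\delta$ about the origin.
\end{enumerate}
For (a), consider the pairs $(c,v\HH)$ with $v\HH\in c\Lambda$ and $|\ip fv|\leq R^2|\ip ev|$. They form a compact set on which $v\HH\neq\infty$, so that $v\HH\in N$. For (b) and (c), the point of $c\Lambda$ above $w\in N/L$ depends continuously on $(c,L,w)$, by the closed graph argument used before. It equals $0$ when $w=0$, and $\CC\times\LL(W)$ is compact.

For (2), suppose that $\rho(\xi,\eta)$ and $\rho(\xi,\eta')$ are less than $r$. Rescaling at $\xi$ and using (a), we get $\rho(\eta,\eta')\leq Cr$. So $\rho$ is a quasi-metric.

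Let $g\inv=c\gamma$, and put $L'=B(g)\inv L$. Since $\det B(g)=1$, the map $N/L'\to N/L$ induced by $g$ has Jacobian $r(g)^{d+2}J(B(g)\inv,L)$. By (a) and (c), the volume of $\pi_{L'}(\Lambda_c(R))$ is bounded above and below, for each fixed $R\geq1$. This gives the first estimate and the doubling property. The second estimate follows from \eqref{norm}, because the finitely many lines chosen to define $m$ span $\Ss$.

For (3), put $h=g\inv g'$. Then $r(h)=1$, and $h$ maps some $\Lambda_{c'}(1)$ into some $\Lambda_c(R')$, where $R'$ depends only on $R$. By (a), $h(0)$ is bounded, and so is $B(h)x$ for all $(x,t)\in\Lambda_{c'}(1)$. By \S\ref{cartan}, a unit vector $u$ most expanded by $B(h)$ can be found in some $L^\flat$. By (c), we can choose $x$ with component $\delta u$ in $L^\flat$. Then $|B(h)x|\geq\delta\|B(h)\|$, so $B(h)$ is bounded.

\subsection{Proof of Lemma \ref{gap}}
By Lemma \ref{zoom}(2) and the covering lemma, $m_L\leq Cm$. Write $m_L=\phi_Lm$. Fix a countable dense subset $\LL_0\subset\LL(W)$, and let $\xi$ be a Lebesgue point of $\phi_L$ for every $L\in\LL_0$. Suppose that $\xi\in D(g_i)$ and $r(g_i)\to0$, but that $\epsilon(g_i)$ is bounded below. Write $g_i\inv=c_i\gamma_i$ and $B_i=B(g_i)\inv$. We derive a contradiction in three steps.

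\subsubsection*{Step 1.}
Pass to a subsequence along which $c_i$ converges, along with the compact factors in the decomposition of $B_i$ given in \S\ref{cartan}. We may also assume that $s_j\to\infty$ for $j\leq j_0$, and that $s_j$ converges for $j>j_0$. Our hypothesis says that $0\leq j_0\leq k-2$.

Write $W=I^+\oplus W^0\oplus I^-$, where $I^\pm$ is spanned by the lines of the $s_j^{\pm1}$ with $j\leq j_0$. Let $k_1,k_2$ be the limits of the compact factors, and $a_0$ the limit of the middle factor on $W^0$. Call $L$ \emph{good} if $k_2L\cap I^-=0$. This is an open condition. For good $L$, the subspace $k_2L$ projects onto $I^+$, and $k_2L\cap(W^0\oplus I^-)$ projects isomorphically onto some $L^0\in\LL(W^0)$. It follows that
$$B_iL\to k_1(I^+\oplus a_0L^0),\qquad\liminf_i\frac{J(B_i,L)}{\|\Ext dB_i\|}>0.$$
In particular, $\phi_L(\xi)>0$ for good $L\in\LL_0$.

Put $\hat L=e\HH\oplus L$, so that $\gamma_i\hat L=c_i\inv(e\HH\oplus B_iL)$. The map $L\mapsto L^0$ is continuous and surjective. So the limits of $\gamma_i\hat L$, for good $L\in\LL_0$, are dense in
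$$\LL_I=\{F\in\LL(V)\mid F\supset I\},$$
where $I$ is an isotropic subspace of dimension $j_0+1\leq k-1$.

\subsubsection*{Step 2.}
For any rescaling $g=(c\gamma)\inv$, we have $J(g\inv,\hat L)=r(g)^{-4}J(B(g)\inv,L)$. Therefore Lemma \ref{zoom}(2) gives
\begin{equation}\label{ratio}
\frac{m_L(D(g))}{m_{L'}(D(g))}\asymp\frac{J(\gamma,\hat L)}{J(\gamma,\hat L')}.
\end{equation}

Now fix $\gamma\in\Gamma$. Choose $c_i'\in\CC$ sending $\gamma\gamma_i\infty$ to $\infty$, so that $g_i'=(c_i'\gamma\gamma_i)\inv$ is a rescaling. The sequence $g_i\inv g_i'=c_i\gamma\inv(c_i')\inv$ is bounded. Hence $D(g_i')$ has radius comparable to $r(g_i)$, and lies within a bounded multiple of $r(g_i)$ of $\xi$.

Let $L,L'\in\LL_0$ be good. As $\xi$ is a Lebesgue point and $m$ is doubling, the left side of \eqref{ratio} tends to $\phi_L(\xi)/\phi_{L'}(\xi)$ along both $g_i$ and $g_i'$. Divide the two estimates, and use
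$$J(\gamma\gamma_i,\hat L)=J(\gamma,\gamma_i\hat L)\,J(\gamma_i,\hat L).$$
Passing to the limit and applying Step 1, we obtain
\begin{equation}\label{comparable}
J(\gamma,F)\leq C\,J(\gamma,F')\qquad\mbox{for all }F,F'\in\LL_I.
\end{equation}
The constant comes from \eqref{ratio} alone, so it does not depend on $\gamma$.

\subsubsection*{Step 3.}
Choose $\gamma\in\Gamma$ with no eigenvalue of modulus one (\S\ref{cartan}). Its contracting subspace $F^-$ is maximal isotropic. Fix $F\in\LL_I$. By Zariski density, after conjugating $\gamma$ within $\Gamma$, we may assume that $F\cap F^-=0$. On the other hand, $\dim I<k$ implies $I^\perp\cap F^-\neq0$, so some $F'\in\LL_I$ meets $F^-$. Then $J(\gamma^j,F)/J(\gamma^j,F')\to\infty$, contrary to \eqref{comparable}.

\subsection{Proof of Lemma \ref{current}}
Let $\Phi\colon N/L\to\Lambda^\circ$ be the inverse of $\pi_L$, and let $r\leq1$ run through a sequence tending to zero.

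\subsubsection*{Step 1: Smoothing.}
Choose a maximal $r$-separated subset $\{\xi_j\}$ of $\Phi(\Delta)$, and rescalings $g_j$ of centre $\xi_j$ and radius $r$. Multiplying them by elements of $K_W$, we may assume that $B(g_j)L=L$, so that they act on $N/L$. The balls $D(g_j)$ cover $\Phi(\Delta)$, have bounded overlap, and lie in a fixed compact set.

By (a), there is a smooth compactly supported function $\psi\geq0$ on $N/L$ that is at least $1$ on every $\pi_L(\Lambda_c(1))$. Put $\psi_j=\psi\circ g_j\inv$. Using the affine structure of $N=W\times\R$, define a smooth map
$$\Phi_r=\frac{\sum_j\psi_j\,\xi_j}{\sum_j\psi_j}\colon\Delta\to N.$$
By (b), there is a constant $R$ such that $\rho(\xi_j,\Phi(w))<Rr$ on the support of $\psi_j$. By transversality and compactness, $\Phi_r\to\Phi$ uniformly.

Partition $\Delta$ into Borel sets $\Delta_i\subset\pi_L(D(g_i))$. Boundedly many $\psi_j$ have support meeting $\Delta_i$, and for these $g_i\inv g_j$ is bounded, by Lemma \ref{zoom}(3). Since $P$ acts affinely, the maps $g_i\inv\Phi_rg_i$ and their first derivatives are uniformly bounded on the uniformly bounded sets $g_i\inv\Delta_i$.

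\subsubsection*{Step 2: Mass.}
Define a $\Ext dW$-valued measure $M_r$ on $N$ by
$$\int\kappa\,dM_r=\int_\Delta\Phi_r^*(\theta\wedge\kappa).$$
Change variables by $g_i$, in both source and target. By Step 1, the contribution of $\Delta_i$ takes the form
$$r^{d+2}\int_{g_i\inv\Delta_i}\kappa_{\Phi_r(g_iw)}\left(\Ext dB(g_i)\,u_i(w)\right)dw,$$
where $u_i(w)\in\Ext dW$ is uniformly bounded. Lemma \ref{zoom}(2) now bounds the total mass of $M_r$ by $C\sum_im(D(g_i))$, which is bounded independently of $r$.

By \eqref{flat}, the component of $M_r$ perpendicular to $\Ss$ has mass at most
$$C\sum_i\epsilon(g_i)\,m(D(g_i))=C\int\sum_i\epsilon(g_i)\,1_{D(g_i)}\,dm.$$
The integrand is bounded and supported in a fixed compact set. By Lemma \ref{gap}, it tends to zero almost everywhere. Hence the integral tends to zero. A subsequence of the $M_r$ therefore converges weakly to an $\Ss$-valued measure $M$, supported in $\Phi(\Delta)$.

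\subsubsection*{Step 3: The limit.}
Let $\beta$ be compactly supported in $N_0$, with $d\beta=\theta\wedge\kappa$. For small $r$, the set $\Phi_r(\partial\Delta)$ misses the support of $\beta$. Stokes' theorem gives $\int\kappa\,dM_r=0$, and so $\int\kappa\,dM=0$.

Finally, let $h$ be a smooth function of integral $1$, compactly supported in the interior of $\Delta$, and take $\kappa=(h\circ\pi_L)\nu_L$. The maps $\pi_L\circ\Phi_r$ converge uniformly to the identity, so they eventually have degree one over the support of $h$. Thus $|\int\kappa\,dM_r|=1$ for small $r$. All the measures are supported in a fixed compact set, so $|\int\kappa\,dM|=1$, and $M$ is non-zero on $N_0$.

\end{document}
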